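# The bifurcation set of a polynomial: an exact criterion and undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bifurcation set of a polynomial is the set of values near which it is not a fibre bundle. We prove that no algorithm computes this set for real polynomials in $n$ variables, for any fixed $n\ge 6$, and we give an algorithm for $n\le 4$. We also characterize the bifurcation set of every real or complex polynomial map in homotopy-theoretic terms, unless the fibres have real dimension four. The main tool is a connection whose horizontal curves cannot escape to infinity, adapted from work of Boumal, Criscitiello and Rebjock on Polyak–Łojasiewicz functions.

## 1. Introduction

Let $\mathbb K=\mathbb R$ or $\mathbb C$, let $f:\mathbb K^n\to\mathbb K^k$ be a polynomial map with $n\ge k$, and put $F_t=f^{-1}(t)$. A value $c$ is *typical* if $f$ is a trivial smooth bundle, possibly with empty fibre, over a neighbourhood of $c$. The other values form the *bifurcation set* $B(f)$.

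This set contains the closure of the set of critical values. It can be larger, because $f$ need not be proper. For example, $x+x^2y$ has no critical point, yet $0$ is a bifurcation value.

Thom [31] proved that $B(f)$ is finite when $k=1$. It is a long-standing problem to determine $B(f)$, and in particular to compute it by an algorithm. See [17, 18], and [10, 11, 30] for recent statements.

### Previous results

Exact answers were known for fibres of real dimension at most two, or under restrictions at infinity.

- For $\mathbb C^2\to\mathbb C$, a regular value is typical exactly when the Euler characteristic of the fibres is constant near it (Suzuki [29], Hà–Lê [14]). Parusiński [25] and Siersma–Tibăr [27] treated complex polynomials with isolated singularities at infinity.
- For $\mathbb R^2\to\mathbb R$, Tibăr–Zaharia [32] gave a criterion. Coste–de la Puente [5] and Dias–Joiţa–Tibăr [7] gave algorithms.
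- Joiţa–Tibăr [18, 19] treated maps whose fibres are real or complex curves. Nguyen [24] gave a homotopy criterion for complex curves. Ishikawa–Nguyen [16] treated real maps with two-dimensional fibres, including $\mathbb R^3\to\mathbb R$.

For general polynomials, only supersets of $B(f)$ were known to be computable, such as the set of generalized critical values [17, 21, 26].

### New results

**Theorem A.** Fix $n$, and consider polynomials $f:\mathbb R^n\to\mathbb R$ with rational coefficients.

1. If $n\le4$, there is an algorithm that computes $B(f)$.
2. If $n\ge6$, no algorithm decides whether $0\in B(f)$, even when $0$ is promised to be a regular value. The same holds with topological triviality in place of smooth triviality.
3. If $n\ge7$, no algorithm decides whether $B(f)$ is empty, even when $f$ is promised to have no critical point.

To state the criterion, let $c$ lie outside the closure of the critical values of $f:\mathbb K^n\to\mathbb K^k$. Let $d$ be the real dimension of the regular fibres, and let $\mathbb B_r$ be the closed ball of radius $r$ about the origin. Make three choices:

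- a radius $R$ such that $\partial\mathbb B_r$ is transverse to $F_c$ for all $r\ge R$;
- an open ball $D$ about $c$, consisting of regular values, such that $\partial\mathbb B_R$ is transverse to $F_t$ for all $t\in D$;
- for each $t\in D$, a radius $R_t>R$ such that $\partial\mathbb B_r$ is transverse to $F_t$ for all $r\ge R_t$.

The radii exist because $|x|^2$ has finitely many critical values on each regular fibre. Put
$$W_t=F_t\cap\{R\le|x|\le R_t\}.$$
This is a compact cobordism from its inner boundary to its outer boundary. It is an *h-cobordism* if both boundary inclusions are homotopy equivalences. A manifold $E$ with compact boundary is an *open collar* if it is diffeomorphic to $\partial E\times[0,\infty)$. The empty manifold is allowed in both definitions.

**Theorem B.** The value $c$ is typical if and only if $F_t\setminus\operatorname{int}\mathbb B_R$ is an open collar for all $t$ near $c$. If $d\ne4$, the following are equivalent:

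- (i) $c$ is typical;
- (ii) $f$ is topologically trivial over a neighbourhood of $c$;
- (iii) $W_t$ is an h-cobordism for all $t$ near $c$.

If $d\neq4$ and $\mathbb K=\mathbb C$, they are also equivalent to each of the following:

- (iv) $f$ is a Serre fibration over a neighbourhood of $c$;
- (v) $F_t\cap\mathbb B_R\hookrightarrow F_t$ is a homotopy equivalence for all $t$ near $c$.

In particular, (v) characterizes the regular bifurcation values of every polynomial $\mathbb C^n\to\mathbb C$ with $n\ne3$, with no hypothesis at infinity.

**Corollary C.** For $n\ge4$, an algorithm computes $B(f)$ for every $f:\mathbb C^n\to\mathbb C$ with algebraic coefficients whose regular fibres are simply connected.

We do not settle computability for real polynomials in five variables, or for complex polynomials in general. For $d=4$ we prove only the open collar criterion.

### Method

Boumal, Criscitiello and Rebjock [3, §4.2] prove that the end-point map of the gradient flow of a smooth Polyak–Łojasiewicz function is a fibre bundle, although it is generally not proper. They use a connection whose horizontal curves conserve the function. Its sublevel sets are proper over the base, so horizontal curves cannot escape.

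We use the same mechanism. A polynomial comes with no conserved function, so in §2 we construct sets that play the role of its sublevel sets. This step is close in spirit to Meigniez's fibration criteria [23] and del Hoyo's construction of complete connections [6]. The use of h-cobordisms between Stein boundaries goes back to Lê–Ramanujam [22].

In [3], exotic examples arise from the fundamental group at infinity. We encode the word problem in that same invariant, following the tradition of Markov and Novikov (see [12]).

We freely use quantifier elimination, effective triangulation and Whitney stratification of semialgebraic sets [1, 2].

## 2. A fibration theorem

Let $\varphi:M\to D$ be a smooth submersion from a manifold without boundary to an open ball in a Euclidean space. A *tube* is a closed subset $C\subset M$ that is a codimension-zero submanifold with boundary, such that $\varphi|_C$ is proper and $\varphi|_{\partial C}$ is a submersion. By Ehresmann's theorem, $C\to D$ is a trivial bundle.

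Fix a tube $C$. Write $M_t$ and $C_t$ for the fibres over $t$, and put $E_t=M_t\setminus\operatorname{int}C_t$.

**Theorem 2.1.**

- (a) If every $E_t$ is an open collar, then $\varphi$ is a trivial smooth bundle.
- (b) If $\varphi$ is smoothly trivial, all the $E_t$ are diffeomorphic. If $\varphi$ is topologically trivial, they are all homeomorphic.

*Proof of (b).* Lift a constant vector field on $D$ to a vector field tangent to $\partial C$. Over a segment from $t$ to $t'$, its flow is defined on a neighbourhood of $C_t$ and carries $C_t$ to $C_{t'}$.

In a trivialization of $\varphi$, this flow becomes an isotopy of that neighbourhood inside one fixed fibre. By the isotopy extension theorem, its restriction to the compact set $C_t$ extends to an ambient isotopy. The topological case of that theorem is [9, Corollary 1.2]. Thus $(M_t,C_t)\cong(M_{t'},C_{t'})$.

*Proof of (a).* Call a smooth vector field on $M$ *admissible* if it has compact support, is tangent to the fibres, and at each point of $\partial C$ either vanishes or points strictly into $C$. Its forward flow maps $C$ into $C$, and hence $\operatorname{int}C$ into $\operatorname{int}C$. Admissibility is preserved by sums and by multiplication by nonnegative smooth functions.

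**Step 1.** *Let $L\subset M$ be compact and let $t\in D$. There are a neighbourhood $V$ of $t$ and an admissible field whose time-one map sends $L\cap\varphi^{-1}(V)$ into $\operatorname{int}C$.*

On $E_t\cong\partial E_t\times[0,\infty)$, take the field $-\chi(r)\partial_r$. Here $\chi\ge0$ has compact support and equals $1$ on an interval $[0,r_0]$ with $L\cap E_t\subset\{r\le r_0\}$. Extend it to a compactly supported field on $M$ tangent to the fibres.

By properness, the extension points strictly inward along $\partial C$ over a neighbourhood of $t$. Multiply it by $\beta\circ\varphi$, where $\beta\ge0$ is supported in that neighbourhood and $\beta(t)>r_0$. The result is admissible, and its time-one map sends $L\cap M_t$ into $\operatorname{int}C$.

The points of $L$ not sent into $\operatorname{int}C$ form a compact set whose projection misses $t$. Let $V$ be the complement of this projection.

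**Step 2.** *Let $L\subset M$ be compact and let $\Pi\subset D$ be a compact polyhedron. There is a diffeomorphism $g$ of $M$ such that*
$$\varphi\circ g=\varphi,\qquad g(C)\subset C,\qquad g\bigl(L\cap\varphi^{-1}(\Pi)\bigr)\subset\operatorname{int}C.$$

We use induction on $j=\dim\Pi$, for all $L$ at once. For empty $\Pi$, take the identity.

By Step 1, we can triangulate $\Pi$ so finely that each $j$-simplex $\sigma$ has an admissible field $\xi_\sigma$ whose time-one map sends $L\cap\varphi^{-1}(\sigma)$ into $\operatorname{int}C$. Put
$$L'=L\cup\bigcup_\sigma\operatorname{supp}\xi_\sigma.$$
Apply the induction hypothesis to $L'$ and the $(j-1)$-skeleton, obtaining $g'$. By compactness, $g'$ sends $L'\cap\varphi^{-1}(O)$ into $\operatorname{int}C$ for some open neighbourhood $O$ of that skeleton.

The compact sets $\sigma\setminus O$ are pairwise disjoint. Choose smooth functions $\chi_\sigma\ge0$ equal to $1$ on $\sigma\setminus O$ and to $0$ on the other such sets. Let $h$ be the time-one map of $\sum_\sigma(\chi_\sigma\circ\varphi)\xi_\sigma$.

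Over $\Pi\setminus O$, the map $h$ sends $L$ into $\operatorname{int}C$, and $g'$ keeps it there. Over $O$, the map $h$ sends $L$ into $L'$, which $g'$ sends into $\operatorname{int}C$. So $g=g'\circ h$ works.

**Step 3.** Fix a closed cube $I\subset D$. For $g$ as in Step 2, the set $g^{-1}(C)$ is a tube. Hence every compact subset of $\varphi^{-1}(I)$ lies in the interior of a tube.

We can therefore choose tubes $C^1,C^2,\dots$ that cover $\varphi^{-1}(I)$ and satisfy $C^j\cap\varphi^{-1}(I)\subset\operatorname{int}C^{j+1}$. Over $\operatorname{int}I$, the hypersurfaces $\partial C^j$ are disjoint and locally finite, and $\varphi$ is a submersion on each. Locally, $d\varphi$ thus has a right inverse whose image is tangent to these hypersurfaces. This condition is convex, so a partition of unity gives a connection tangent to every $\partial C^j$.

A horizontal lift of a compact segment starts in some $C^j$ and cannot cross $\partial C^j$. It stays in a compact set, so it exists over the whole segment. Lifting the segments that start at the centre of $I$ trivializes $\varphi$ over $\operatorname{int}I$. Lifting them backwards gives the smooth inverse.

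Thus $\varphi$ is locally trivial. A smooth bundle over a ball is trivial. ∎

## 3. Proof of Theorem B

Let $W$ be a compact orientable smooth $d$-manifold with $\partial W=\partial_-\sqcup\partial_+$. Let $\widehat W$ be $W$ with $\partial_+\times[0,\infty)$ attached. It is diffeomorphic to $W\setminus\partial_+$.

**Lemma 3.1.**

- (a) If $\widehat W$ is homeomorphic to $\partial_-\times[0,\infty)$, then $W$ is an h-cobordism.
- (b) If $W$ is an h-cobordism and $d\ne4$, then $\widehat W$ is an open collar.

*Proof.* (a) A homeomorphism preserves boundaries, so $\partial_-\hookrightarrow\widehat W$ is a homotopy equivalence.

For $\partial_+$, choose neighbourhoods of infinity $S'\subset T\subset S\subset\widehat W$, where $S$ and $S'$ are tails of the attached collar and $T$ is a tail of the assumed product structure. The inclusions $S'\to S$ and $T\to\widehat W$ are homotopy equivalences. So $T\to S$ has both a left and a right homotopy inverse. It follows that $S\to\widehat W$, and hence $\partial_+\to W$, is a homotopy equivalence.

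(b) For $d\le2$, an h-cobordism is a product by the classification of manifolds. For $d=3$, it is a product by [15, Theorem 10.2] and the Poincaré conjecture, proved by Perelman. For $d\ge5$, we use the weak h-cobordism theorem: a smooth h-cobordism of dimension at least five, with any fundamental group, satisfies $W\setminus\partial_+\cong\partial_-\times[0,\infty)$ [28]. ∎

Call a map a *$\pi_1$-equivalence* if it is bijective on components and induces an isomorphism on the fundamental group of each component.

**Lemma 3.2.** Let $N'\subset\operatorname{int}N$ be compact orientable smooth $d$-manifolds. Suppose that $\partial N'\to N'$ and $\partial N\to N$ are $\pi_1$-equivalences. Then $W=N\setminus\operatorname{int}N'$ is an h-cobordism if and only if $N'\to N$ is a homotopy equivalence.

*Proof.* If $W$ is an h-cobordism, then $N=N'\cup W$ deformation retracts to $N'$.

Conversely, suppose $N'\to N$ is a homotopy equivalence. We may assume $N$ is connected. Then $N'$, $\partial N'$, $\partial N$ and $W$ are connected. By van Kampen's theorem, $\pi_1W\to\pi_1N$ is an isomorphism. So the inclusions identify the fundamental groups of all five spaces with one group $\pi$.

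Excision gives
$$H_*(W,\partial N';\mathbb Z\pi)=H_*(N,N';\mathbb Z\pi)=0.$$
By Whitehead's theorem, $\partial N'\to W$ is a homotopy equivalence. Poincaré–Lefschetz duality then gives $H_*(W,\partial N;\mathbb Z\pi)=0$, so $\partial N\to W$ is one too. ∎

*Proof of Theorem B.* The set $C=f^{-1}(D)\cap\mathbb B_R$ is a tube in $f^{-1}(D)$. Morse theory for $|x|^2$ shows that $E_c$ is an open collar and that $E_t\cong\widehat W_t$. The first assertion now follows from Theorem 2.1.

Regular fibres are orientable, so the lemmas apply. Clearly (i) implies (ii). Theorem 2.1(b) and Lemma 3.1(a) show that (ii) implies (iii). Lemma 3.1(b) and Theorem 2.1(a) show that (iii) implies (i).

Now let $\mathbb K=\mathbb C$. Clearly (i) implies (iv). Assume (iv), and shrink $D$ accordingly. Every inclusion $F_t\to f^{-1}(D)$ is then a homotopy equivalence. So are $C_t\to C$ and $C_c\to F_c$. Taking $t=c$ shows that $C\to f^{-1}(D)$ is a homotopy equivalence. Hence so is every $C_t\to F_t$, which is (v).

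Finally, assume (v) and write $d=2m$. Put $N'=F_t\cap\mathbb B_R$ and $N=F_t\cap\mathbb B_{R_t}$. Then $N'\to N$ is a homotopy equivalence.

- If $m\ge3$, we use that $|x|^2$ is strictly plurisubharmonic. By the Andreotti–Frankel argument, $N$ and $N'$ have handle decompositions with indices at most $m$. Dually, each is built from its boundary by handles of index at least $m\ge3$. So their boundary inclusions are $\pi_1$-equivalences, and Lemma 3.2 applies.
- If $m=1$, excision and duality give $H_*(W_t,\partial_\pm)=0$. Each component of $W_t$ is then an annulus with one boundary circle on each side.
- If $m=0$, then $W_t$ is empty.

In each case (iii) holds. ∎

## 4. Algorithms

We prove Theorem A(1) and Corollary C. The set of generalized critical values
$$\Lambda(f)=\bigl\{c:\ \exists (x_j),\ f(x_j)\to c,\ (1+|x_j|)\,|\nabla f(x_j)|\to0\bigr\}$$
is finite and contains $B(f)$ [21, 26]. It is first-order definable, so it can be computed. So can the set of critical values. It remains to test each regular value $c\in\Lambda(f)$.

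By quantifier elimination, find $R$ and $D$ as in §1 with $D\cap\Lambda(f)=\{c\}$. By Theorem 2.1(b), the diffeomorphism type of $E_t$ is locally constant on $D\setminus\{c\}$. By Theorem B and Lemma 3.1, it suffices to test whether $W_t$ is an h-cobordism for one algebraic $t$ in each component of $D\setminus\{c\}$. For each such $t$, compute $R_t$ and triangulate $F_t\cap\mathbb B_{R_t}$ compatibly with $W_t$ and its two boundary parts.

*Proof of Corollary C.* The spaces $C_t\cong C_c\simeq F_c$ and $F_t$ are simply connected. By Whitehead's theorem and the proof of Theorem B, $W_t$ is an h-cobordism exactly when
$$H_*(F_t\cap\mathbb B_{R_t},\,F_t\cap\mathbb B_R;\mathbb Z)=0.$$
This can be checked from the triangulation. ∎

*Proof of Theorem A(1).* For $n\le3$, the manifold $W_t$ has dimension at most two. Components and Euler characteristics decide the question.

Let $n=4$. First check that each component $W$ of $W_t$ has exactly one boundary component on each side. We claim that such a $W$ is an h-cobordism if and only if both maps $\pi_1\partial_\pm\to\pi=\pi_1W$ are onto.

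Necessity is clear. Suppose both maps are onto. The pairs $(W,\partial_\pm)$ are then 1-connected, so their homology and cohomology with $\mathbb Z\pi$ coefficients vanish in degrees at most $1$. Duality in dimension three gives $H_*(W,\partial_\pm;\mathbb Z\pi)=0$ in all degrees.

The preimage of $\partial_\pm$ in the universal cover of $W$ is therefore a connected surface with $H_1=0$. Such a surface is simply connected. So $\pi_1\partial_\pm\to\pi$ is an isomorphism, and Whitehead's theorem proves the claim.

Friedl and Wilton [13, Theorem 1] give an algorithm that takes a finite presentation of a compact 3-manifold group and decides membership in a given finitely generated subgroup. Applying it to each generator of $\pi$ decides surjectivity. ∎

## 5. Undecidability in six or more variables

We prove Theorem A(2). We will build a polynomial whose fibres near $0$ are two copies of the complement of a 2-complex in $\mathbb R^{n-1}$. At the value $0$, a piece is attached to the complex. This preserves its homotopy type if a given word is trivial, and enlarges its fundamental group otherwise.

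### 5.1. Neighbourhoods of semialgebraic sets

Let $Y\subset\mathbb R^d$ be compact and semialgebraic. There is a proper continuous semialgebraic function $\alpha\ge0$ that vanishes exactly on $Y$ and is smooth off $Y$ [2, §2.7]. For any closed semialgebraic $Z\supset Y$ and all small $\eta>0$,
$$Y\hookrightarrow Z\cap\{\alpha\le\eta\}\quad\text{is a homotopy equivalence.}\tag{1}$$
This is a standard consequence of triangulation and Hardt's triviality theorem; see [2, Chapter 9] and [8].

Take $Z=\mathbb R^d$ and $\eta$ below every positive critical value of $\alpha$. We call $N=\{\alpha\le\eta\}$ a *regular neighbourhood* of $Y$. It is a compact smooth domain, it can be taken arbitrarily small, and $N\setminus Y$ is an open collar on $\partial N$.

If $\dim Y\le d-3$, paths and homotopies of paths can be pushed off $Y$ by general position. In that case
$$\partial N\hookrightarrow N\quad\text{is a $\pi_1$-equivalence.}\tag{2}$$

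### 5.2. Two building blocks

Let $\Gamma\subset\mathbb R^2\times\{0\}\subset\mathbb R^4$ be the unit circle. A *block* is a compact subset of $\mathbb R^4$ that contains $\Gamma$, has dimension at most two, and has the form $\{p_0=0,\ p_1\le0\}$ for rational polynomials $p_0,p_1$.

We use one elementary fact. A semialgebraic set of dimension at most two, defined over the real algebraic numbers, lies in an algebraic set $\{p_0=0\}$ of dimension at most two with $p_0$ rational. To see this, take the union of the Galois conjugates of its complex Zariski closure, and sum the squares of rational defining equations.

**Lemma 5.1.** There is a connected block $Q=\{q_0=0,\ q_1\le0\}$ such that $Q/\Gamma$ is contractible and $\pi_1\Gamma\to\pi_1Q$ is injective but not surjective.

*Proof.* Drill an open polyhedral tunnel from the top to the bottom of the solid cylinder $\{x_1^2+x_2^2\le1,\ |x_3|\le1\}\subset\mathbb R^3$, along an arc tied in a trefoil. The result $T$ is a trefoil exterior with meridian $\Gamma$.

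Coning off a meridian makes $T$ simply connected and acyclic, so $T/\Gamma$ is contractible. The meridian has infinite order, and the trefoil group is not cyclic. Thus $(T,\Gamma)$ has the required homotopy properties.

Triangulate $(T,\Gamma)$ over the real algebraic numbers and collapse all 3-simplices through free faces. This leaves a deformation retract $Q_0\supset\Gamma$ of dimension at most two. Choose an algebraic set $Z=\{q_0=0\}\supset Q_0$ in $\mathbb R^4$ as above.

Fix a semialgebraic Whitney stratification of $Z$. Choose $\alpha$ and $\eta$ as in (1) for $Y=Q_0$, with $\eta$ a regular value of $\alpha$ on every stratum.

By the Weierstrass theorem, there is a rational polynomial $q_1$ that is positive outside $\{\alpha\le2\eta\}$, uniformly close to $\alpha-\eta$ on that set, and $C^1$-close to it near $\{\alpha=\eta\}$. Positivity at infinity is obtained by adding $(|x|^2/\rho^2)^e$ with $\rho$ and then $e$ large.

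For $0\le\tau\le1$, put $\beta_\tau=(1-\tau)(\alpha-\eta)+\tau q_1$. These functions are negative on $Q_0$ and positive outside a fixed compact set. Each has $0$ as a regular value on every stratum of $Z$. By Thom's first isotopy lemma, the sets $Z\cap\{\beta_\tau\le0\}$ form a trivial family over $[0,1]$.

Each member includes into the total space by a homotopy equivalence. The inclusions of $Q_0$ at $\tau=0$ and $\tau=1$ are homotopic in the total space. By (1), $Q_0\hookrightarrow Q:=Z\cap\{q_1\le0\}$ is therefore a homotopy equivalence. It is the identity on $\Gamma$, so $Q$ has the required properties. ∎

The block $Q$ is fixed from now on. We also fix a finitely presented torsion-free group $G$ with unsolvable word problem. Collins and Miller [4] construct such a group, of cohomological dimension two.

**Lemma 5.2.** From a word $w$ in the generators of $G$, one can compute a block $P=\{p_0=0,\ p_1\le0\}$ with the following properties. If $w=1$ in $G$, then $\Gamma$ is null-homotopic in $P$. If $w\ne1$, then $\Gamma$ has infinite order in the fundamental group of its component of $P$.

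*Proof.* Attach the mapping cylinder of a loop representing $w$ to a presentation complex of $G$, and triangulate. This gives a finite simplicial 2-complex $X$ with $\pi_1X=G$, in which a cycle $\Delta$ of three edges represents the conjugacy class of $w$.

Map the vertices to distinct rational points of the moment curve in $\mathbb R^4$, and extend linearly. Any five of these points are affinely independent. So two distinct points of $X$ can have the same image only if they lie in the interiors of disjoint triangles. This happens at most once for each pair of triangles.

The image $X'$ is thus $X$ with finitely many points identified. It is homotopy equivalent to a wedge of $X$ with circles, and $G\to\pi_1X'$ is injective.

Compute a bounded open polyhedral neighbourhood of $X'$ that retracts onto $X'$. An affine map followed by a radial rescaling in a plane gives an explicit semialgebraic homeomorphism of $\mathbb R^4$ taking $\Delta$ to $\Gamma$. Let $P_0$ and $O$ be the images of $X'$ and of its neighbourhood.

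Enumerate pairs of rational polynomials until
$$P_0\subset P=\{p_0=0,\ p_1\le0\}\subset O\qquad\text{and}\qquad\dim P\le2.$$
These conditions are decidable. The search terminates: take $p_0$ from the fact above, and take $p_1$ negative on $P_0$ and positive outside $O$, again by the Weierstrass theorem.

The set $P$ is compact and retracts onto $P_0$. So $\pi_1P_0\to\pi_1P$ is injective. Since $G$ is torsion-free, the lemma follows. ∎

### 5.3. The polynomial

Let $n\ge6$, with coordinates $(x,u,y)\in\mathbb R^{n-2}\times\mathbb R\times\mathbb R$. Regard $\Gamma$, $P$ and $Q$ as subsets of $\mathbb R^4\times\{0\}\subset\mathbb R^{n-2}$. Accordingly, replace $p_0$ by $p_0^2+\sum_{i>4}x_i^2$, and likewise for $q_0$. Define
$$
\begin{aligned}
\kappa&=(x_1^2+x_2^2-1)^2+\textstyle\sum_{i>2}x_i^2,\\
a&=\kappa\,\bigl(p_0^2+(u+1)^2\bigr)\bigl(q_0^2+u^2\bigr),\\
b&=u^2(u^2-1)+\kappa\,\bigl(u^2p_1+(u+1)^2q_1\bigr),
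\end{aligned}
$$
and
$$f_w=u+\bigl(a^2y^4+by^2-2-u^2\bigr)^2.$$
This rational polynomial is computable from $w$. Theorem A(2) follows from the next proposition.

**Proposition 5.3.** Every value in $(-1,1)$ is a regular value of $f_w$. If $w=1$ in $G$, then $f_w$ is smoothly trivial near $0$. If $w\ne1$, then $f_w$ is not topologically trivial near $0$.

*Proof.* **Step 1: the fibres.** Put $A=\{(x,u):a=0,\ b\le0\}$.

If $x\in\Gamma$, then $a=0$, and $b\le0$ exactly when $|u|\le1$. If $x\notin\Gamma$, then $\kappa>0$, and $a$ vanishes in just two cases. Either $u=-1$ and $p_0=0$, where $b=\kappa p_1$; or $u=0$ and $q_0=0$, where $b=\kappa q_1$. Hence
$$A=(\Gamma\times[-1,1])\cup(P\times\{-1\})\cup(Q\times\{0\}).$$

Let $\Phi=a^2y^4+by^2$. Over $A$ we have $\Phi\le0$. Over a point outside $A$, the set $\{y>0:\Phi>0\}$ is an interval, which $\Phi$ maps onto $(0,\infty)$ with positive derivative. Also, $\Phi$ is even in $y$.

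So the substitution $s=\Phi-2-u^2$ maps each of the two sets $\{\Phi>0,\ \pm y>0\}$ diffeomorphically onto
$$\{(x,u,s):(x,u)\notin A,\ s>-2-u^2\}.$$
It turns $f_w$ into $u+s^2$.

If $s\le-2-u^2$, then $u+s^2\ge u+4+4u^2>3$. Thus $|f_w|<1$ forces $\Phi>0$, and $|u+s^2|<1$ forces $s>-2-u^2$. Using $t=u+s^2$ as a coordinate, we identify $f_w^{-1}(-1,1)$ with two disjoint copies of
$$\mathcal M=\{(x,s,t):|t|<1,\ (x,t-s^2)\notin A\},$$
and $f_w$ with the projection to $t$. This proves the first assertion.

Put $d=n-1\ge5$ and $\ell_t=\sqrt{1+t}$. The fibre of $\mathcal M$ over $t$ is $\mathbb R^d\setminus Y_t$, where
$$Y_t=Y_t'\cup\bigl(Q\times\{s:s^2=t\}\bigr),\qquad Y_t'=\bigl(\Gamma\times[-\ell_t,\ell_t]\bigr)\cup\bigl(P\times\{\pm\ell_t\}\bigr).$$
So $Y_t$ is a cylinder with a copy of $P$ at each end. It has zero, one or two copies of $Q$ attached, according as $t<0$, $t=0$ or $t>0$. Its dimension is $2\le d-3$.

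**Step 2: reduction to a homotopy question.** Let $\lambda_t:[-\ell_t,\ell_t]\to[-1,1]$ be the odd continuous function that vanishes on $[0,\sqrt{\max(t,0)}]$ and then increases affinely to $\lambda_t(\ell_t)=1$. Define
$$r_t:Y_t\to Y_0,\qquad r_t(x,s)=(x,\lambda_t(s)).$$
The displacement of $r_t$ tends uniformly to zero as $t\to0$.

Choose a regular neighbourhood $N_0$ of $Y_0$ and a closed ball $\mathbb B$ containing $N_0$ in its interior. Let $D$ be an interval about $0$ so small that, for $t\in D$, the segment from each point of $Y_t$ to its image under $r_t$ lies in $\operatorname{int}N_0$. For $t\in D\setminus\{0\}$, choose a regular neighbourhood $N_t\subset\operatorname{int}N_0$ of $Y_t$, and put $V_t=N_0\setminus\operatorname{int}N_t$.

The inclusion $Y_t\to N_0$ is homotopic to $r_t$ followed by $Y_0\to N_0$. By (1), $r_t$ is a homotopy equivalence if and only if $N_t\to N_0$ is. By (2) and Lemma 3.2,
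$$r_t\text{ is a homotopy equivalence}\iff V_t\text{ is an h-cobordism}.\tag{3}$$

The set $(\mathbb B\setminus\operatorname{int}N_0)\times D$ is a tube in the part of $\mathcal M$ over $D$. For this tube,
$$E_t=(\mathbb R^d\setminus\operatorname{int}\mathbb B)\sqcup(N_0\setminus Y_t).$$
The first piece is an open collar. The second is an open collar when $t=0$. When $t\neq0$, it is $\widehat V_t$, with $\partial_-=\partial N_0$.

Apply Theorem 2.1 to the two copies of $\mathcal M$, and use Lemma 3.1 and (3). We obtain two implications.

- If $r_t$ is a homotopy equivalence for all $t\in D$, then $f_w$ is smoothly trivial over $D$.
- If $f_w$ is topologically trivial near $0$, then $r_t$ is a homotopy equivalence for all small $t$.

**Step 3: the case $w=1$.** Each circle $\Gamma\times\{s\}$ is null-homotopic in $Y_t'$, by Lemma 5.2. Attaching $Q$ along such a circle is equivalent, relative to $Y_t'$, to taking a wedge with $Q/\Gamma$. This space is contractible. So $Y_t'\to Y_t$ is a homotopy equivalence for every $t$.

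The restriction $r_t:Y_t'\to Y_0'$ is homotopic to the homeomorphism $(x,s)\mapsto(x,s/\ell_t)$. Hence $r_t:Y_t\to Y_0$ is a homotopy equivalence, and $f_w$ is smoothly trivial near $0$.

**Step 4: the case $w\ne1$.** Base all fundamental groups on $\Gamma\times\{0\}$. The projection $(x,s)\mapsto x$ maps $Y_0'$ to $P$. So $\pi_1\Gamma\to\pi_1Y_0'$ is injective, by Lemma 5.2. By van Kampen's theorem,
$$\pi_1Y_0=\pi_1Y_0'*_{\pi_1\Gamma}\pi_1Q,$$
and both amalgamating maps are injective.

In such an amalgam, the two factors embed and meet exactly in $\pi_1\Gamma$. Since $\pi_1Q\ne\pi_1\Gamma$, the map $\pi_1Y_0'\to\pi_1Y_0$ is not onto.

For $t<0$, the map $r_t$ has image $Y_0'$. It is therefore not a homotopy equivalence, and $f_w$ is not topologically trivial near $0$. ∎

## 6. Polynomials without critical points

We prove Theorem A(3), using three classical results.

- There is a computable sequence of triangulated PL homology 5-spheres for which simple connectivity is undecidable (S. P. Novikov; see [12]).
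- Every PL homology 5-sphere is smoothable and bounds a smooth contractible 6-manifold (Kervaire [20]). The double of that manifold is a homotopy 6-sphere, hence $S^6$. So the homology sphere embeds smoothly in $S^6$.
- A smooth homotopy 5-sphere is diffeomorphic to $S^5$, and every smoothly embedded $S^5\subset S^6$ is carried to the equator by a diffeomorphism of $S^6$ [33, §9].

Let $\Sigma$ belong to Novikov's sequence. Embed it in $S^6$ so that it passes through both poles. Approximating a defining function in $C^1$ gives a rational polynomial $q$ on $\mathbb R^7$ with three properties: it vanishes at both poles, $0$ is a regular value of $q|_{S^6}$, and $Z=S^6\cap\{q=0\}$ is homotopy equivalent to $\Sigma$.

Such a $q$ can be found by a dovetailed search. The first two properties are decidable. The third has a finite certificate, by simplicial approximation.

Project stereographically from the north pole and clear denominators. This gives $p\in\mathbb Q[z_1,\dots,z_6]$ with $p(0)=0$ and with $0$ as a regular value. Its zero set $H$ is $Z$ minus a point. Define the polynomial
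$$g(x,y)=\frac{p(yx)}{y},\qquad(x,y)\in\mathbb R^6\times\mathbb R.$$

**The polynomial $g$ has no critical point.** For $y\ne0$, use the coordinates $z=yx$ and $y$. A critical point of $p(z)/y$ would satisfy $p=0$ and $\nabla p=0$, which is impossible. For $y=0$, we have $\nabla_xg=\nabla p(0)\ne0$.

**If $B(g)$ is empty, then $\Sigma$ is simply connected.** In this case $\mathbb R^7\cong g^{-1}(0)\times\mathbb R$, so $g^{-1}(0)$ is contractible. The map $g^{-1}(0)\to H$, $(x,y)\mapsto yx$, has the section $z\mapsto(z,1)$. So $H$ is contractible, and $Z\simeq\Sigma$ is simply connected.

**If $\Sigma$ is simply connected, then $B(g)$ is empty.** By the third result above, some diffeomorphism $\psi$ of $\mathbb R^6$ fixes $0$ and maps $\{z_1=0\}$ onto $H$. Then $p(\psi(z))=z_1v(z)$, with $v$ smooth and nowhere zero.

By Hadamard's lemma, $\Psi(x,y)=(\psi(yx)/y,\ y)$ extends smoothly across $y=0$. The same construction with $\psi^{-1}$ gives its inverse. We have
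$$g\circ\Psi(x,y)=x_1v(yx).$$
This is the first coordinate of the map $(x,y)\mapsto\bigl(v(yx)\,x,\ y/v(yx)\bigr)$. That map preserves $yx$, so replacing $v$ by $1/v$ gives its smooth inverse. Thus $g$ becomes a coordinate function after a diffeomorphism of $\mathbb R^7$, and $B(g)$ is empty.

This proves Theorem A(3) for $n=7$. Adding variables on which $g$ does not depend preserves all three statements, which proves it for every $n\ge7$. ∎
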